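\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\prt}{\partial}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\Eu}{\mathcal E}
\newcommand{\Sc}{\mathcal S}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\Large\bf Bulk of circular beta-ensembles and finite size corrections to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$ we prove that the correlation functions and spacing distributions of the circular beta-ensemble have complete asymptotic expansions in $N^{-2}$. Each term is a universal differential operator applied to the Sine$_\beta$ limit. The first term confirms a conjecture of Forrester and Shen, and the second is also found explicitly. The tool is a two-component linear system for a spiked ensemble, which extends the diffusion equations known at the spectral edges to general local statistics. We also treat smooth potentials with positive equilibrium density. There the first correction has the same form and is proportional to a Schwarzian derivative.
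\end{abstract}

\section{Introduction}

Dyson's beta-ensemble on the unit circle is the gas of $N$ points $\zeta_i=e^{i\theta_i}$ with probability density proportional to
$$
\prod_{i<j}|\zeta_i-\zeta_j|^{\beta}\cdot\prod_{k=1}^Ne^{-\frac\beta2NV(\theta_k)}. \eqno(1.1)
$$
For $V=0$ this is the circular ensemble. Killip and Stoiciu \cite{KS} proved that its rescaled angles $N\theta_i/2\pi$ converge in law to a stationary simple point process. The limit is the Sine$_\beta$ process of Valk\'o and Vir\'ag \cite{VV1}, see \cite{Na}. A quantitative operator version of the convergence is in \cite{VV2}, and correlation functions of the limit are studied in \cite{QV,AN}. For potentials on the real line, universality of the limit was shown in \cite{BEY,Sh,BFG}.

Corrections to the limit drew attention because for $\beta=2$ they model the deviations seen in the spacings of Riemann zeros \cite{BBLM,BFM}. Let $p_N(k;s)$ be the density of the rescaled spacing with $k$ points in between, and let $\mathcal P_N(s;\xi)=\sum_k(1-\xi)^kp_N(k;s)$, $0\le\xi\le1$. Forrester and Shen \cite{FS} found that
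$$
\mathcal P_N=\mathcal P_\infty-\frac1{6\beta N^2}\frac{d^2}{ds^2}\left(s^2\mathcal P_\infty\right)+O(N^{-4}) \eqno(1.2)
$$
for $\beta=1,2,4$, using Painlev\'e equations. They also proved it for the two-point function ($\xi=0$) at even $\beta$, and conjectured it for all $\beta$. As noted in \cite{Bo3}, no comparable form was found for the higher corrections to the spacings, even at the classical values. At the soft edge, corrections linear in derivatives of the limit law were discovered by Bornemann \cite{Bo1,Bo3}, who proves them up to a finite order for $\beta=2$.

Our approach comes from the edges. There a rank one perturbation, or spike, turns the distribution of the extreme eigenvalue into a solution of a Fokker-Planck (FP) equation \cite{BV,RR}. At the hard edge, with $\kappa=\beta/2$ and spike parameter $x$, it reads
$$
\left(\kappa t\prt_t+x^2\prt_{xx}+(ax-x^2-1/t)\prt_x\right)\mathcal F=0. \eqno(1.3)
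$$
Rumanov \cite{Ru} realized $\mathcal F$ as the first component of a two-component first order system, rational in the spike parameter, and analyzed that system power by power. With scalar components this leads to Painlev\'e III for $\beta=2,4$.

Our system also has two components, but the second is a measure. The system closes for all $\beta$ and for statistics of any number of points. Two values of the spike give the unperturbed ensembles with $N$ and $N-1$ points, so that integrating in the spike yields a recursion in $N$. This proves (1.2) and its extension to all orders and all correlation functions.

\section{Main results}

First let $V=0$. Order the angles in $(-\pi,\pi]$ and put $x_i=N\theta_i/2\pi$. Fix $d\ge1$ and a bounded real function $c$ of $d-1$ positive integers. For $w\in C_c^\infty(\R^d)$ define
$$
\Phi_w=\sum_{i_1<\dots<i_d}c(i_2-i_1,\dots,i_d-i_{d-1})\,w(x_{i_1},\dots,x_{i_d}),\qquad
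E_N[w]=\E\Phi_w=\int w\rho_N. \eqno(2.1)
$$
Let $\rho$ be defined in the same way for Sine$_\beta$ of intensity one. For $c=1$, $\rho_N$ is the $d$-point correlation function on the chamber $x_1<\dots<x_d$. Indicator functions $c$ give joint densities of spacings. The choice $d=2$, $c(j)=(1-\xi)^{j-1}$ gives $\mathcal P_N(x_2-x_1;\xi)$.

We use the vector fields and their transposes
$$
L_k=\sum_{j=1}^dx_j^{k+1}\prt_j,\qquad L_k^*=-\sum_{j=1}^d\prt_j\circ x_j^{k+1}, \eqno(2.2)
$$
and give both of them degree $k+1$. The expansions below hold in two senses: as distributions on $\R^d$, and uniformly with all derivatives on compact subsets of the open chamber. Smoothness of $\rho$ in the open chamber is part of the claim.

\begin{theorem}
Let $\beta>0$. There are operators $D_1,D_2,\dots$ such that, for every $M$,
$$
\rho_N=\rho+\sum_{j=1}^MN^{-2j}D_j\rho+O(N^{-2M-2}). \eqno(2.3)
$$
Each $D_j$ is a noncommutative polynomial of degree at most $2j$ in $L_0^*,L_1^*,\dots$. Its coefficients lie in $\mathbb Q[1/\beta,\pi^2]$ and do not depend on $d$ or $c$.
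\end{theorem}

\begin{theorem}
With $\Eu=-L_0^*=d+\sum_jx_j\prt_j$,
$$
D_1\rho=-\frac1{6\beta}\Eu(\Eu-1)\rho, \eqno(2.4)
$$
$$
D_2\rho=\frac{\Eu(\Eu-1)}{\beta^2}\left(\frac{\Eu(\Eu-1)}{72}-\frac{2\Eu-1-\frac\beta2-\frac2\beta}{30}\right)\rho
+\frac{\pi^2}{180\beta}\sum_{i<j}\prt_i\prt_j\left((x_i-x_j)^4\rho\right). \eqno(2.5)
$$
In particular, (1.2) holds for every $\beta>0$ and $s>0$.
\end{theorem}

{\bf Remark.} For $d=2$ and functions of $s=x_2-x_1$ one has $\Eu(\Eu-1)=\prt_s^2\circ s^2$, which gives the last assertion. No probability density $p$ on $(0,\infty)$ satisfies $(s^2p)''=0$, so the rate $N^{-2}$ is exact. As a check, for the two-point function at $\beta=2$ the formulas give $-\frac13\sin^2\pi s$ and $-\frac1{15}\pi^2s^2\sin^2\pi s$, in agreement with $\rho_N=1-\sin^2(\pi s)/(N\sin(\pi s/N))^2$.

\medskip

Now let $V$ be smooth on the circle, and let $|D|$ be the Fourier multiplier $|k|$. We assume that $\varrho=1-|D|V$ is strictly positive. Then $\varrho\,d\theta/2\pi$ is the equilibrium measure. Unfold the angles by their exact mean density: $x_i$ is the integral of the one-point function from $0$ to $\theta_i$. Define $\rho_N^V$ by (2.1) in these coordinates.

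\begin{theorem}
For every $\beta>0$ there are noncommutative polynomials $D_j^V$ in the $L_k^*$, independent of $d$ and $c$, such that for every $M\ge2$
$$
\rho_N^V=\rho-\frac{\Sc}{6\beta N^2}\Eu(\Eu-1)\rho+\sum_{j=3}^MN^{-j}D_j^V\rho+O(N^{-M-1}), \eqno(2.6)
$$
$$
\Sc=\left.\frac{\varrho^2+3(\varrho')^2-2\varrho\varrho''}{\varrho^4}\right|_{\theta=0}. \eqno(2.7)
$$
\end{theorem}

The number $\Sc$ is twice the Schwarzian derivative of $\tan(\theta/2)$ with respect to $\int_0^\theta\varrho$. Thus, when $\Sc>0$, the local statistics agree up to $O(N^{-3})$ with those of a circular ensemble of size about $N/\sqrt{\Sc}$.

Section 3 constructs the spiked ensemble and its linear system. Section 4 turns the system into a recursion in $N$, and section 5 solves the recursion. This gives Theorems 1 and 2 for distributions, and section 6 makes them pointwise. Theorem 3 is proved in section 7. Throughout, $\kappa=\beta/2$ and $\hbar=1/\kappa$. Test functions are supported in a fixed cube, $N$ is large, and the constant in every estimate involving $w$ is a multiple of some $C^K$ norm of $w$.

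\section{Spiked circular ensemble and its linear system}

\subsection{The spike}

Let $V=0$ and $N=n+1$. Attach to the points weights $(q_i)$ with the Dirichlet$(\kappa,\dots,\kappa)$ law, independent of the points, and define the Schur function $f$ by
$$
\frac{1+\zeta f(\zeta)}{1-\zeta f(\zeta)}=\sum_iq_i\frac{\zeta_i+\zeta}{\zeta_i-\zeta}.
$$
This is a bijection between probability measures with $N$ atoms and Blaschke products of degree $n$, see \cite{Si}. Put $h=\bar f$. Comparing poles, residues and derivatives at zero, we see that the $\zeta_i$ are the fixed points of $h$ on the circle, and
$$
q_i=\frac1{1+|f'(\zeta_i)|},\qquad \alpha:=h(0)=\sum_iq_i\zeta_i. \eqno(3.1)
$$

We use the theorem of Killip and Nenciu \cite{KN}. It says that the Verblunsky coefficients $\alpha_0,\dots,\alpha_n$ of this measure are independent, that $\alpha_n$ is uniform on the circle, and that for $k<n$ the density of $\alpha_k$ in the disk is proportional to $(1-|\alpha_k|^2)^{\kappa(n-k)-1}$. These coefficients are the Schur parameters of $f$ \cite{Si}. Hence one step of Schur's algorithm gives
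$$
h=g_\alpha\circ\bar b,\qquad g_\alpha(\zeta)=\frac{\zeta+\alpha}{1+\bar\alpha\zeta}. \eqno(3.2)
$$
Here $b$ is independent of $\alpha=\bar\alpha_0$, its law is invariant under multiplication by unimodular constants, and the solutions of $b=1$ form the circular ensemble with $n$ points.

We spike the model by replacing $h$ with $g\circ h$, where $g$ is an automorphism of the disk. Related rank one perturbations appear in \cite{FR}.

\begin{lemma}
The law of the spiked measure depends only on $a=g(0)$. Its density with respect to the unspiked law is
$$
k_a(\alpha)=\left(\frac{1-|a|^2}{|1-\bar a\alpha|^2}\right)^{\nu},\qquad \nu=\kappa n+1. \eqno(3.3)
$$
As $a\to a_0$ with $|a_0|=1$, the atoms away from $a_0$ converge in law to the circular ensemble with $n$ points.
\end{lemma}

\begin{proof}
The map $g\circ g_\alpha$ equals $g_{g(\alpha)}$ composed with a rotation, and $b$ absorbs the rotation. So the spike only replaces $\alpha$ by $g(\alpha)$ in (3.2). The density of $\alpha$ with respect to hyperbolic area is proportional to $(1-|\alpha|^2)^\nu$, and (3.3) follows.

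For the limit take $g=g_a$. The atoms solve $h=g_a^{-1}$, and $g_a^{-1}\to-a_0$ with all derivatives away from $a_0$. So they converge to the solutions of $\bar b=g_\alpha^{-1}(-a_0)$. The right-hand side is a unimodular number independent of $b$.
\end{proof}

\subsection{The system}

We pass to the right half-plane and to a scale midway between $n$ and $n+1$:
$$
y=\frac{1+a}{1-a}=v+iu,\qquad \eta=\frac1{2n+1},\qquad x=\frac{(n+\frac12)\theta}{2\pi},
$$
$$
z=2\pi ix,\qquad \tau=i\tan\frac\theta2=\tanh\eta z. \eqno(3.4)
$$
From now on $0<v\le1$ and $|u|\le1$. The Poisson kernel at $\zeta=e^{i\theta}$ is
$$
\Pi=\frac{1-|a|^2}{|\zeta-a|^2}=\frac{v(1-\tau^2)}{(1+\tau y)(1-\tau\bar y)}. \eqno(3.5)
$$
We also need the vector field $X=(1-a\bar\zeta)a\prt_a+(1-\bar a\zeta)\bar a\prt_{\bar a}$, that is,
$$
X=\frac{(y-1)(1+\tau y)}{1+\tau}\prt_y+\frac{(\bar y-1)(1-\tau\bar y)}{1-\tau}\prt_{\bar y}. \eqno(3.6)
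$$
Let $\E_y$ be the spiked expectation, and evaluate $\Phi_w$ in the scale (3.4). Define a number and two compactly supported complex measures in $x$:
$$
F[w]=\E_y\Phi_w,\qquad C=\E_y\sum_i(\prt_{z_i}\Phi_w)\delta_{x_i},\qquad
B=(n+\tfrac12)\,\E_y\sum_i\frac{q_i}{\Pi(\zeta_i)}(\prt_{z_i}\Phi_w)\delta_{x_i}.
$$
With $\ell_k=(2\pi i)^kL_k$, the moments of $C$ are values of $F$:
$$
\int z^{k+1}dC=F[\ell_kw]. \eqno(3.7)
$$
Write $\lambda^{L_0}w(x)=w(\lambda x)$. Lemma 1 gives
$$
F|_{y=1}=E_{n+1}\circ(1+\eta)^{-L_0},\qquad F|_{v\to0}=E_n\circ(1-\eta)^{-L_0}. \eqno(3.8)
$$

\begin{lemma}
With $\K=2\Pi-1+2\hbar\Pi X$,
$$
\prt_yF=-\int\frac{\tau\,dB}{1+\tau y},\qquad \prt_{\bar y}F=-\int\frac{\tau\,dB}{1-\tau\bar y},\qquad (1+\eta\K)B=C. \eqno(3.9)
$$
\end{lemma}

\begin{proof}
Compose the spiked $h$ with a flow of automorphisms whose angular velocity on the circle is $\sigma(\theta)$. Differentiating the fixed point equation gives $\sigma-|f'|\dot\theta_i=\dot\theta_i$. So $\dot\theta_i=q_i\sigma(\theta_i)$ by (3.1). The function $\Phi_w$ is smooth with bounded gradient on configurations of distinct points, so we may differentiate under the expectation.

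Put $t=\tan(\theta/2)$. The flows $\prt_u$ and $u\prt_u+v\prt_v$ have $\sigma=-2t^2/(1+t^2)$ and $\sigma=-2t/(1+t^2)$, respectively. Since $2v\prt_y=(u\prt_u+v\prt_v)-(u+iv)\prt_u$, we get
$$
v\prt_yF=-\E_y\sum_iq_i\frac{t_i(1-\tau_i\bar y)}{1+t_i^2}\prt_{\theta_i}\Phi_w.
$$
By (3.5) and $t\prt_\theta=(n+\frac12)\tau\prt_z$, this is the first equation. The second follows in the same way.

For the third, fix the points and let $\E_q$ be the Dirichlet average. Let $e_i$ be a vertex of the simplex. The vector field $q_i(q-e_i)$ has no flux through the boundary, and its divergence with respect to the Dirichlet law is $\kappa Nq_i-\kappa$. Therefore
$$
\kappa\,\E_qk_a=\E_q\,q_i\left(\kappa N+(\alpha-\zeta_i)\prt_\alpha+(\bar\alpha-\bar\zeta_i)\prt_{\bar\alpha}\right)k_a.
$$
Put $P=1/\Pi$. Taking logarithmic derivatives in (3.3) and (3.5), one finds
$$
\left((\alpha-\zeta)\prt_\alpha+(\bar\alpha-\bar\zeta)\prt_{\bar\alpha}\right)k_a=(X+\nu(P-1))k_a,\qquad XP=P(P-1).
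$$
At $\zeta=\zeta_i$ these identities give
$$
\kappa\,\E_qk_a=(X+\nu P+\kappa-1)\E_q[q_ik_a]=(\kappa n+\kappa\Pi+\Pi X)\left(P\,\E_q[q_ik_a]\right).
$$
Multiply by $\hbar(\prt_{z_i}\Phi_w)\delta_{x_i}$, sum over $i$ and average over the points.
\end{proof}

{\bf Remark.} Formally replace $\Phi_w$ by a function of the number of points in the arc $(0,\theta)$. Then $F$ depends on the spike only through $\gamma=2\arg(1+\tau y)$, and eliminating $B$ gives the circular counterpart of the FP equation (1.3),
$$
\prt_\theta F=n\prt_\gamma F+\frac4\beta\,\frac{\sin\frac\gamma2\sin\frac{\gamma-\theta}2}{\sin\frac\theta2}\,\prt_\gamma^2F.
$$
The proofs use only (3.9).

\medskip

Let $\nabla$ stand for either $v\prt_y$ or $v\prt_{\bar y}$, and let $\|\cdot\|$ be the total variation norm.

\begin{lemma}
For every $l\ge0$, uniformly in $y$,
$$
|\nabla^lF|+\|\nabla^lC\|+n^{-1}\|\nabla^lB\|=O(n^{d+l/2}). \eqno(3.10)
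$$
\end{lemma}

\begin{proof}
Clearly $|\Phi_w|+\sum_i|\prt_{z_i}\Phi_w|=O(n^d)$. Let $y_\alpha$ be the image of $\alpha$ in the half-plane and let $\delta=|g_a^{-1}(\alpha)|$. Then
$$
v\prt_y\log k_a=\nu\left(\frac12-\frac v{y+\bar y_\alpha}\right),
$$
which has modulus $\nu\delta/2$. Higher $\nabla$-derivatives of $\log k_a$ are $\nu$ times polynomials in $v/(y+\bar y_\alpha)$ and its conjugate, so they are $O(n)$. Hence $|\nabla^lk_a|\le C_l(\sqrt n+n\delta)^lk_a$. Also $|\nabla^lP|\le C_lP$ by (3.5).

Next, $1-|\alpha|^2=\sum_jq_j|\zeta_j-\alpha|^2\ge q_i|\zeta_i-\alpha|^2$. With Harnack's inequality this gives $q_iP(\zeta_i)\le(1+\delta)/(1-\delta)$. Under $\E_y$ the variable $\delta^2$ has the Beta$(1,\kappa n)$ law, so
$$
\E_y\left[\frac{1+\delta}{1-\delta}(\sqrt n+n\delta)^l\right]=O(n^{l/2}).
$$
Differentiating the definitions of $F,C,B$, written with the density $k_a$, now gives (3.10).
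\end{proof}

\section{Recursion in the number of points}

Let $\U$ be the enveloping algebra of the Lie algebra spanned by $\ell_0,\ell_1,\dots$, with $[\ell_j,\ell_k]=(k-j)\ell_{j+k}$. It acts on test functions for every $d$. We write $A\simeq\sum_jA_j$ if, for every $K$, each sufficiently long partial sum differs from $A$ by $O(n^{-K})$.

Expand the operator below in powers of $\eta$ at fixed $z$:
$$
\frac\tau{1+\tau y}(1+\eta\K)^{-1}=\sum_{j\ge1}\sum_{k=0}^{j-1}\eta^jz^{k+1}R_{jk},\qquad R_{10}=1. \eqno(4.1)
$$
Since $\Pi$ contains the factor $v$, each $R_{jk}$ is a polynomial in $y,\bar y,\nabla$, of order less than $j$ in $\nabla$. By (3.9) and (3.10),
$$
B=\sum_{p<M}(-\eta\K)^pC+(-\eta\K)^MB,\qquad \|\nabla^l(\eta\K)^MB\|=O(n^{d+1+(l-M)/2}).
$$
Taylor expansion of the coefficients in $\eta z$, together with (3.7), now gives
$$
\prt_yF[w]\simeq-\sum_{j\ge1}\eta^j\sum_{k<j}R_{jk}F[\ell_kw]. \eqno(4.2)
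$$
This is uniform in $y$ and remains valid after applying $\nabla^l$. There is a similar equation for $\prt_{\bar y}F$, with the same leading term.

We next remove the derivatives from the right-hand side. Consider a term $\eta^jp\,\nabla^lF[Aw]$, where $p$ is a polynomial and $A\in\U$, and call $l/2-j$ its size. By Lemma 3 the term is $O(n^{d+l/2-j})$. If $l\ge1$, apply (4.2) or its companion to the innermost derivative. Up to an arbitrarily small power of $n$, this produces finitely many terms, with higher powers of $\eta$ and with sizes smaller by at least $3/2$. After finitely many steps each term either has no derivatives or is $O(n^{-K})$.

So every $\nabla^lF$ is asymptotically a series in undifferentiated values of $F$. In the same way,
$$
\prt_vF[w]\simeq\sum_{j\ge1}\eta^jF[G_jw],\qquad G_j\in\U[y,\bar y],\qquad G_1=-2L_0.
$$
Integrate from $v=0$ using (3.8), and iterate. Each iteration gains a factor $\eta$, while $F=O(n^d)$. We obtain
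$$
F[w]\simeq\sum_{j\ge0}\eta^jE_n\left[(1-\eta)^{-L_0}J_jw\right],\qquad J_j\in\U[y,\bar y]. \eqno(4.3)
$$
Here $J_0=1$, $J_1=-2vL_0$, and $J_j$ is divisible by $y+\bar y$ for $j\ge1$.

Put $y=1$ and replace $w$ by $(1+\eta)^{L_0}w$. The terms of order $\eta$ add up to $L_0-2L_0+L_0=0$. Therefore
$$
E_{n+1}[w]-E_n[w]\simeq\sum_{j\ge2}n^{-j}E_n[A_jw],\qquad A_j\in\U. \eqno(4.4)
$$

\begin{lemma}
$E_N$ has an asymptotic expansion $e(N)=\sum_{j\ge0}N^{-j}e_j$ in distributions, and $e_0=\rho$.
\end{lemma}

\begin{proof}
Suppose that $E_n[w]=O(n^r)$ for all $w$, with $r$ a positive half-integer. Summing (4.4) improves the exponent to $\max(r-1,0)$. Starting from $r=d+\frac12$, we find that $E_n[w]$ is bounded. Then (4.4) shows that it converges with error $O(1/n)$.

Now suppose that an expansion with error $O(n^{-p})$ holds for all $w$. Then (4.4) expands the difference, starting at $n^{-2}$, with error $O(n^{-p-2})$. Summing from $n$ to infinity expands $E_n[w]$ with error $O(n^{-p-1})$.

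The case $c=1$, for all $d$, shows that the number of points in a bounded window has bounded moments. So $\Phi_w$ is uniformly integrable. It is also continuous at simple configurations. The convergence in law from \cite{KS,Na} therefore identifies $e_0$ with $\rho$.
\end{proof}

\section{Explicit operators}

\subsection{Reduction to one variable}

By (4.3) and Lemma 4, $F$ has an asymptotic series $\hat F$ in $\eta$ whose coefficients are polynomials in $y,\bar y$. All derivatives of $F$ have locally uniform expansions too, so the series can be differentiated termwise. Thus $\hat F$ satisfies (4.2) formally. At each order this is a polynomial identity, and it holds with $y$ and $\bar y$ regarded as independent variables.

The vector field (3.6) is tangent to the line $\bar y=1$, so we may restrict to that line. Put
$$
Z=z+\log(\cosh\eta z+y\sinh\eta z),\qquad Z_y=\frac\tau{1+\tau y},\qquad Z_z=1+\eta\frac{y+\tau}{1+\tau y}. \eqno(5.1)
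$$
At $\bar y=1$ we have $1+\eta\K=Z_z+\hbar\eta(y^2-1)\prt_y$, and (4.2) becomes
$$
\prt_yY=-\left\langle Z_y\left(Z_z+\hbar\eta(y^2-1)\prt_y\right)^{-1}\right\rangle Y. \eqno(5.2)
$$
The brackets mean that we expand in $\eta$ and read $\langle z^{k+1}R\rangle Y$ as $(RY)\ell_k$.

The right-hand side contains a factor $\eta$, so a formal solution is determined by its value at one point. Let $Y(y,\eta)\in\U[y][[\eta]]$ be the solution with $Y(0,\eta)=1$. Then $\hat F(y)=\hat F(0)\circ Y(y,\eta)$ on our line.

Equation (5.2) is invariant under $(y,\eta)\to(-y,-\eta)$, and hence so is $Y$. The line meets $y+\bar y=0$ at $y=-1$, so the two values in (3.8) are attained at $y=1$ and $y=-1$. With $m=1/(2\eta)$ we conclude that
$$
e(m+\tfrac12)=e(m-\tfrac12)\circ T(\eta), \eqno(5.3)
$$
$$
T(\eta)=W(-\eta)^{-1}W(\eta),\qquad W(\eta)=Y(1,\eta)(1+\eta)^{\ell_0}. \eqno(5.4)
$$

Since $Y=1-\eta y\ell_0+O(\eta^2)$, we have $T=1+O(\eta^2)$. So the coefficient of $m^{-j-1}$ in (5.3) determines $e_j$ from $e_0,\dots,e_{j-1}$. It follows that $e(N)=e_0\circ U(N)$, where $U=1+\sum_{j\ge1}N^{-j}U_j$ is the unique solution in $\U[[1/N]]$ of
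$$
U(m+\tfrac12)=U(m-\tfrac12)T(\eta). \eqno(5.5)
$$
Because $T(-\eta)=T(\eta)^{-1}$, the series $U(-N)$ solves the same equation. Hence $U_j=0$ for odd $j$.

\subsection{Degrees}

First, $T=1$ when $\hbar=0$. In that case (5.2) reads $\prt_yY=-Y\mathcal L$, where $\mathcal L\in\U[y][[\eta]]$ is the vector field $(Z_y/Z_z)\prt_z$. The substitution operator $\mathcal Z:w\mapsto w\circ Z$ satisfies $\prt_y\mathcal Z=\mathcal L\mathcal Z$, so $Y\mathcal Z$ is constant in $y$. At $y=\pm1$ we have $Z=(1\pm\eta)z$, which gives $W(\eta)=W(-\eta)$.

Second, in (5.2) each $\ell_k$ comes with at least $\eta^{k+1}$, and each $\hbar$ comes with a further $\eta$. So the coefficient of $\hbar^p\eta^j$ in $Y$, and then in $T$, has degree at most $j-p$.

Together these facts show that the coefficient $T_j$ of $\eta^j$ has degree at most $j-1$ for $j\ge1$. Induction in (5.5) gives $\deg U_j\le j$.

In terms of the $\ell_k$, the coefficients of $U_j$ lie in $\mathbb Q[\hbar]$. A monomial $\ell_{k_1}\cdots\ell_{k_r}$ is a real or imaginary operator according to the parity of $\sum k_i$. The $e_j$ are real, so the odd monomials may be discarded. Let $D_j$ be the transpose of what remains of $U_{2j}$. This proves Theorem 1 for distributions.

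\subsection{The first two terms}

By the degree bound, the real part of $U_2$ is a polynomial in $\ell_0$. The real part of $U_4$ is such a polynomial plus a combination of $\ell_1^2$, $\ell_0\ell_2$ and $\ell_2$.

To find the polynomials, apply the homomorphism $\ell_0\mapsto-\Delta$, $\ell_k\mapsto0$ for $k\ge1$. It turns (5.2) into
$$
\hbar\eta(y^2-1)Y''+(1+\eta y)Y'=\eta\Delta Y.
$$
For $\Delta=k+\hbar k(k-1)$ with $k$ a positive integer, this has the polynomial solution ${}_2F_1(-k,k-1+\kappa;\kappa N;\frac{1-y}2)$, where $N=m+\frac12$. That solution is a power series in $\eta$, hence a multiple of $Y$. The Chu-Vandermonde sum and (5.5) give
$$
T=\left(\frac{N-1}N\right)^{\Delta}\prod_{j=0}^{k-1}\frac{N+\hbar j}{N-1-\hbar j},\qquad
U=\prod_{j=0}^{k-1}\frac{\Gamma(N+1+\hbar j)}{\Gamma(N-\hbar j)\,N^{1+2\hbar j}},
$$
the latter in the sense of Stirling's series. In terms of Bernoulli polynomials,
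\begin{align*}
\log U&=-\sum_{j=0}^{k-1}\left(\frac{B_3(1+\hbar j)}{3N^2}+\frac{B_5(1+\hbar j)}{10N^4}\right)+\dots\\
&=-\hbar\Delta(\Delta-1)\left(\frac1{12N^2}+\frac{2\hbar\Delta-\hbar^2-\hbar-1}{120N^4}\right)+\dots. \tag{5.6}
\end{align*}
This holds for infinitely many $\Delta$, hence identically. The transpose of $-L_0$ is $\Eu$, so we have (2.4) and the first part of (2.5).

For $\ell_1^2$ and $\ell_0\ell_2$, keep in the coefficient of $\hbar^p\eta^j$ only the part of degree $j-p$. Commutators lower the degree, so the $\ell_k$ now commute, and $Z_z$ is replaced by $1$. Equation (5.2) gives
$$
\frac{\prt_yY}Y=-\Lambda+\hbar\eta(1-y^2)\Lambda^2+O(\hbar^2),\qquad
\Lambda=\eta\ell_0-\eta^2y\ell_1+\eta^3(y^2-\tfrac13)\ell_2+\dots.
$$
Hence the parts of degree $j-1$ of the $T_j$ have generating function
$$
\hbar\eta\int_{-1}^1(1-y^2)\Lambda^2dy=\frac43\hbar\eta^3\ell_0^2+\frac4{45}\hbar\eta^5(3\ell_1^2-4\ell_0\ell_2)+\dots.
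$$
By (5.5), at top degree this equals $\prt_m\log U(m)$. So $U_4$ contains the term $\pi^2(3L_1^2-4L_0L_2)/(180\beta)$. Now
$$
Q:=\sum_{i<j}(x_i-x_j)^4\prt_i\prt_j=3L_1^2-4L_0L_2+2L_2+L_{-1}L_3,
$$
and $e_0\circ L_{-1}=0$ by stationarity. Thus (2.5) holds up to a multiple of $L_2^*\rho$, with a coefficient independent of $d$. Take $d=1$ and $c=1$. Then $\rho_N=\rho=1$, both sides of (2.5) vanish, and $L_2^*\rho=-3x^2$. So that coefficient is zero, and Theorem 2 is proved for distributions.

\section{Pointwise expansions}

\begin{lemma}
Consider (1.1) with smooth $V$, in coordinates $x=N\phi(\theta)/2\pi$, where $\phi$ is an increasing circle diffeomorphism fixing $0$. Suppose that each moment of the number of points in an arc of length $1/N$ is bounded, uniformly in $N$ and in the arc. Suppose also that $\rho_N$ has an expansion in distributions whose leading term is $\rho$ and whose other terms are differential operators with polynomial coefficients applied to $\rho$. Then $\rho$ is smooth in the open chamber, and the expansion holds there locally uniformly with all derivatives.
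\end{lemma}

\begin{proof}
For $\xi\in C_c^\infty(\R)$ let $L_\xi=\sum_i\xi(x_i)\prt_{x_i}$, acting on configurations. Changing variables along its flow gives $\E[L_\xi\Psi]=-\E[S_\xi\Psi]$, where
$$
S_\xi=L_\xi\log(\text{density of the }x_i)+\sum_i\xi'(x_i).
$$
The one-point terms of $S_\xi$ are $O(1)$ and vanish outside the support of $\xi$. A pair term $\beta L_\xi\log|\zeta_i-\zeta_j|$ is smooth across $x_i=x_j$, and it vanishes unless one of the two points is in that support. Together with its derivatives it is $O((1+|x_i-x_j|)^{-1})$. Summing over unit intervals, we see that $S_\xi$ and its iterated derivatives along such vector fields have $L^p$ norms $O(\log N)$ for every finite $p$.

Let $w$ be supported in a product of $d$ disjoint closed intervals. Then $\Phi_{\prt_jw}=L_{\xi_j}\Phi_w$, where $\xi_j$ is one on the $j$-th interval and zero on the others. Repeated integration by parts gives
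$$
|\E\Phi_{\prt^\gamma w}|\le C_\gamma(\log N)^{|\gamma|}\|w\|_\infty .
$$
So every local Sobolev norm of $\rho_N$ is bounded by a power of $\log N$.

The difference $\rho_{2N}-\rho_N$ is $O(1/N)$ in some negative Sobolev norm. By interpolation it is $O(N^{-1/2})$ in every local Sobolev norm, and summing over powers of two shows that $\rho$ is smooth. In the same way, a remainder which is $O(N^{-K})$ as a distribution is $O(N^{1-K})$ in every local $C^l$ norm. Since $K$ is arbitrary, dropping the surplus terms gives the claim.
\end{proof}

For $V=0$ the moment hypothesis follows from Lemma 4 and rotation invariance. This completes the proofs of Theorems 1 and 2.

\section{Transition to a general potential}

We combine the unfolding idea of \cite{Sh,BFG} with loop equations in the manner of \cite{Jo,BG}. For $0\le s\le1$, let $\E_s$ refer to the potential $sV$, and put
$$
\varrho_s=1-s+s\varrho,\qquad \phi_s(\theta)=\int_0^\theta\varrho_s,\qquad M=\sum_i\delta_{\theta_i}-N\varrho_s\frac{d\theta}{2\pi}.
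$$
Let $G_s[w]=\E_s\Phi_w$ in the coordinates $x=N\phi_s(\theta)/2\pi$, so that $G_0=E_N$. All estimates below are uniform in $s$ and under rotations of $V$.

\subsection{Loop equations}

We first need a rough bound on $M$. Put $r=1-1/N$ and use $|\zeta_i-\zeta_j|\le r^{-1/2}|1-r\zeta_i\bar\zeta_j|$. Normalize $V$ to have mean zero. Expanding the logarithm and completing the square, we find that the logarithm of (1.1) is at most
$$
\kappa N^2\sum_{k\ge1}\frac{|\hat\varrho_s(k)|^2}k-\kappa\sum_{k\ge1}\frac{r^k}k|\hat M(k)|^2+O(N\log N).
$$
Jensen's inequality, with independent points of density $\varrho_s$, bounds the logarithm of the normalizing constant from below by the first term minus $O(N)$. Also $|\hat M(k)|\le2N$ always. Hence $|\hat M(k)|\le|k|N^{2/3}$ for all $k$, outside an event of probability at most $e^{-N}$. For smooth kernels $f$ of $p$ variables this gives
$$
\E_s\left|\int f\,dM^{\otimes p}\right|=O(N^{2p/3}). \eqno(7.1)
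$$

Let $H$ be the Hilbert transform on the circle, so that $H\prt_\theta=|D|$ and $sV'=H\varrho_s$. To a smooth function $f$ associate
$$
\xi=-\frac{Hf-Hf(0)}{\kappa\varrho_s},\qquad Q_\xi(\theta,\theta')=\frac{\xi(\theta)-\xi(\theta')}2\cot\frac{\theta-\theta'}2,
$$
$$
R_\xi=(1-\kappa)\int\xi'\,dM+\kappa\iint Q_\xi\,dM\,dM,\qquad \gamma_\xi=(1-\kappa)\int\xi'\varrho_s\frac{d\theta}{2\pi}.
$$
The divergence of $L_\xi=\sum_i\xi(\theta_i)\prt_{\theta_i}$ with respect to (1.1) is
$$
\sum_i\xi'(\theta_i)+\kappa\sum_{i\ne j}Q_\xi(\theta_i,\theta_j)-\kappa Ns\sum_i(V'\xi)(\theta_i)=-N\int f\,dM+N\gamma_\xi+R_\xi.
$$
Integration by parts therefore yields
$$
\E_s\left[\Psi\int f\,dM\right]=\gamma_\xi\E_s\Psi+\frac1N\E_s[(L_\xi+R_\xi)\Psi]. \eqno(7.2)
$$
For $f=\kappa V$ the vector field is $\xi_*=\prt_s\phi_s/\varrho_s$. Applying (7.2) with $\Psi=\Phi_w$ and with $\Psi=1$, we get
$$
\prt_sG_s[w]=\E_s[L_{\xi_*}\Phi_w]-\kappa N\,\mathrm{Cov}_s\left(\int V\,dM,\Phi_w\right)=-\mathrm{Cov}_s(R_{\xi_*},\Phi_w). \eqno(7.3)
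$$
Since $\xi(0)=0$, Taylor's formula gives
$$
\frac1NL_\xi\Phi_w\simeq\sum_{k\ge0}\frac{\lambda_k(f)}{N^{k+1}}\Phi_{L_kw},\qquad \lambda_0(f)=\xi'(0)=-\frac{|D|f(0)}{\kappa\varrho_s(0)}, \eqno(7.4)
$$
with continuous linear functionals $\lambda_k$ on smooth functions.

Consider a term $N^{-j}\E_s[\Phi_{Aw}\int f\,dM^{\otimes p}]$ with $A\in\U$, and call $2p/3-j$ its size. By (7.1) it is $O(N^{d+2p/3-j})$. If $p\ge1$, apply (7.2) in the first variable of $f$. The operator $N^{-1}L_\xi$ acts on $\Phi_{Aw}$ by (7.4). It turns another factor $\int g\,dM$ into a constant plus $N^{-1}\int\xi g'\,dM$.

Each resulting term has either fewer factors of $M$, or at most one more factor together with an additional $1/N$. The kernels remain smooth, and the size drops by at least $1/3$. After finitely many steps only terms with $p=0$ remain, up to $O(N^{-K})$. The same procedure with $\Phi_w$ replaced by $1$ produces exactly the terms containing no $L_k$, and these cancel in the covariance. Thus
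$$
\prt_sG_s[w]\simeq\sum_{j\ge1}N^{-j}G_s[A_j(s)w], \eqno(7.5)
$$
where $A_j(s)\in\U$ has no constant term and, by (7.4), has degree at most $j$.

Iterated integration in $s$ and Theorem 1 give a complete expansion of $G_1$, with terms in $e_0\circ\U$. For $c=1$ this bounds the moments of local counts at every base point. So Lemma 5 makes the expansion pointwise.

\subsection{The Schwarzian term}

The operator $A_1$ is a multiple of $L_0$. A term $N^{-2}L_0^2$ in (7.5) can arise only when both factors of $M$ in the quadratic part of $R_{\xi_*}$ are removed by the leading term of (7.4). Its coefficient is therefore $-\kappa(\lambda_0\otimes\lambda_0)(Q_{\xi_*})$.

Taking $\xi=e^{ik\theta}$, one sees that $Q_\xi$ contains no Fourier mode with frequencies of opposite signs. So $|D|\otimes|D|$ acts on it as $-\prt_\theta\prt_{\theta'}$. On the diagonal, $\prt_\theta\prt_{\theta'}Q_\xi=(\xi'''+\xi')/6$. The coefficient is thus
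$$
\left.\frac{\xi_*'''+\xi_*'}{6\kappa\varrho_s^2}\right|_{\theta=0}=-\frac{\prt_s\Sc_s}{6\beta},\qquad
\Sc_s=\left.\frac{1-2\{\phi_s,\theta\}}{\varrho_s^2}\right|_{\theta=0}. \eqno(7.6)
$$
Here $\{\phi,\theta\}$ is the Schwarzian derivative. We used that at $\theta=0$, where $\xi_*$ vanishes, $\prt_s\varrho_s=\xi_*'\varrho_s$ and $\prt_s\{\phi_s,\theta\}=\xi_*'''+2\xi_*'\{\phi_s,\theta\}$.

Since $\Sc_0=1$ and $\Sc_1=\Sc$, eqs.~(2.4), (7.5) and (7.6) give, for some constants $a,b_0,b_1$,
$$
G_1=e_0\circ\exp\left(\frac{aL_0}N+\frac1{N^2}\left(b_0L_0+b_1L_1-\frac{\Sc}{6\beta}L_0(L_0+1)\right)\right)+O(N^{-3}), \eqno(7.7)
$$
the exponential being a formal series.

It remains to pass to the exact unfolding. By the case $d=1$, the one-point function in the coordinate $x$ has a smooth expansion $1-a/N+\dots$, whose coefficient of $N^{-j}$ is a polynomial of degree less than $j$ for $j\ge1$. The unfolding map is its integral from $0$. Substitution of this map acts on test functions as a series in $\U[[1/N]]$, so both kinds of expansion persist.

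The substitution removes $a$ from (7.7), and at order $N^{-2}$ it changes only $b_0$ and $b_1$. The one-point function is now exactly one, whereas (7.7) gives $1-(b_0+2b_1x)/N^2+O(N^{-3})$. Hence the new $b_0$ and $b_1$ vanish. This proves Theorem 3.

\section{Conclusions}

On the circle, the Sine$_\beta$ process determines the finite size corrections of every order, through operators that do not depend on the statistic. The two-component system (3.9) suffices to prove this for all $\beta$, without any reduction to a Painlev\'e transcendent.

The factor $\Eu-1$ in (2.4) is a divergence in the spacing variables. This agrees with the absence of an $N^{-2}$ term in the distribution of spacing ratios, found for $\beta=2$ by Nishigaki \cite{Ni}. A proof of that statement for all $\beta$ would require test functions without compact support, which we have not treated. We also make no claim about convergence of the series (2.3), or about ensembles whose spectrum has edges.

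\begin{thebibliography}{99}

\bibitem{AN} T. Assiotis, J. Najnudel, Moments of C$\beta$E field partition function, Sine$_\beta$ correlations and stochastic zeta, arXiv:2602.08739.

\bibitem{BFG} F. Bekerman, A. Figalli, A. Guionnet, Transport maps for $\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).

\bibitem{BV} A. Bloemendal, B. Vir\'ag, Limits of spiked random matrices I, Probab. Theory Related Fields 156 (2013).

\bibitem{BBLM} E. Bogomolny, O. Bohigas, P. Leboeuf, A. Monastra, On the spacing distribution of the Riemann zeros: corrections to the asymptotic result, J. Phys. A 39 (2006).

\bibitem{Bo1} F. Bornemann, Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge, arXiv:2403.07628.

\bibitem{Bo3} F. Bornemann, Asymptotic expansions of Gaussian and Laguerre ensembles at the soft edge III: generating functions, SIGMA 22 (2026), 047.

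\bibitem{BFM} F. Bornemann, P. Forrester, A. Mays, Finite size effects for spacing distributions in random matrix theory: circular ensembles and Riemann zeros, arXiv:1608.04638.

\bibitem{BG} G. Borot, A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, Comm. Math. Phys. 317 (2013).

\bibitem{BEY} P. Bourgade, L. Erd\H{o}s, H.-T. Yau, Universality of general $\beta$-ensembles, Duke Math. J. 163 (2014).

\bibitem{FR} P. Forrester, E. Rains, Jacobians and rank 1 perturbations relating to unitary Hessenberg matrices, Int. Math. Res. Not. (2006).

\bibitem{FS} P. Forrester, B.-J. Shen, Finite size corrections in the bulk for circular $\beta$ ensembles, arXiv:2505.09865.

\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).

\bibitem{KN} R. Killip, I. Nenciu, Matrix models for circular ensembles, Int. Math. Res. Not. (2004).

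\bibitem{KS} R. Killip, M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, Duke Math. J. 146 (2009).

\bibitem{Na} F. Nakano, Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble, J. Stat. Phys. 156 (2014).

\bibitem{Ni} S. Nishigaki, Distributions of consecutive level spacings of circular unitary ensemble and their ratio: finite-size corrections and Riemann $\zeta$ zeros, arXiv:2507.10193.

\bibitem{QV} Y. Qu, B. Valk\'o, On the pair correlation function of the Sine$_\beta$ process, arXiv:2509.15446.

\bibitem{RR} J. Ram\'irez, B. Rider, Diffusion at the random matrix hard edge, Comm. Math. Phys. 288 (2009); Spiking the random matrix hard edge, Probab. Theory Related Fields 169 (2017).

\bibitem{Ru} I. Rumanov, Hard edge for beta-ensembles and Painlev\'e III, arXiv preprint (December 2012).

\bibitem{Sh} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014).

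\bibitem{Si} B. Simon, Orthogonal Polynomials on the Unit Circle, Part 1, Amer. Math. Soc., 2005.

\bibitem{VV1} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, Invent. Math. 177 (2009).

\bibitem{VV2} B. Valk\'o, B. Vir\'ag, Operator limit of the circular beta ensemble, Ann. Probab. 48 (2020).

\end{thebibliography}

\end{document}
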